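\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{On embeddings of doubling metric spaces into Banach spaces with the Radon-Nikod\'ym property and into reflexive spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We characterize the complete doubling metric spaces, and more generally the proper spaces of finite Nagata dimension, which admit bilipschitz embeddings into Banach spaces with the Radon-Nikod\'ym property (RNP). Such an embedding exists if and only if the space has a bilipschitz copy, in an arbitrary Banach space, in which all curve fragments are differentiable almost everywhere. An equivalent intrinsic condition is that the metric is determined, up to a constant, by a sequence of real $1$-Lipschitz functions whose local Lipschitz constants tend to zero at every point.

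We prove that every such space embeds into a reflexive space. It follows that a Banach space has the RNP if and only if each of its doubling subsets admits a bilipschitz embedding into a reflexive space.
\medskip

\noindent{\bf Keywords:} bilipschitz embedding, Borel determinacy, curve fragment, doubling metric space, Nagata dimension, Radon-Nikod\'ym property, reflexivity
\medskip

\noindent{\bf 2020 Mathematics Subject Classification.} Primary: 46B85; Secondary: 03E15, 30L05, 46B10, 46B22.

\tableofcontents

\section{Introduction and the main results}\label{S:Intro}

There are two standard ways of showing that a metric space has no bilipschitz embedding into a Banach space with the RNP. The first is differentiation with respect to a measure. It was developed by Cheeger and Kleiner \cite{CK06,CK09} and by Lee and Naor \cite{LN06}, and applies to the Heisenberg group and to the Laakso spaces. The second was introduced by Ostrovskii \cite{Ost13} in response to Johnson's question on metric characterizations of the RNP and of reflexivity. It produces a divergent martingale out of the difference quotients of the embedding along a suitably chosen geodesic.

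Ostrovskii \cite{Ost14a} proved that every non-RNP space contains a bilipschitz image of a \emph{thick family of geodesics}, a structure to which the second method applies. He also showed \cite{Ost14b} that the Heisenberg group contains no such image, and singled out the following problem.

\begin{problem}[\cite{Ost14b}]\label{P:Main}
Characterize the metric spaces which admit bilipschitz embeddings into Banach spaces with the RNP.
\end{problem}

Gartland \cite{Gar19} asked whether some form of differentiation accounts for all cases of non-embeddability. The closest results known to us concern two opposite situations. Aliaga, Gartland, Petitjean and Proch\'azka \cite{AGPP22} proved that every complete purely $1$-unrectifiable space embeds into a space with the RNP. Caamano, Eriksson-Bique and Soultanis \cite{CES26} proved that a Lipschitz differentiability space with such an embedding is countably rectifiable.

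The purpose of this paper is to give an answer to Problem \ref{P:Main} for all doubling spaces. No measure is involved, and nothing is assumed about the supply of curves. We need two definitions.

\begin{definition}
A metric space is \emph{doubling} if each ball can be covered by a bounded number of balls of half the radius. It is \emph{proper} if its closed balls are compact. It has \emph{Nagata dimension at most $d$} if there is a constant $C_N$ with the following property: for each $r>0$ the space has a cover by sets of diameter at most $C_Nr$ such that each set of diameter at most $r$ meets at most $d+1$ members of the cover.
\end{definition}

The completion of a doubling space is proper and has finite Nagata dimension \cite{LS05}. The Nagata dimension is a bilipschitz invariant and does not increase when we pass to subsets.

\begin{definition}
A \emph{fragment} in a metric space $M$ is a Lipschitz map $\gamma:K\to M$, where $K\subset\R$ is compact. A subset $M$ of a Banach space is called \emph{regular} if every fragment in $M$ is differentiable almost everywhere. (Derivatives are limits in norm, taken along $K$.)
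\end{definition}

All Banach spaces are real. We write $\Lip\psi$ for the Lipschitz constant of a function $\psi$ and put
\[\lip\psi(z)=\lim_{r\to0}\Lip\left(\psi|_{B(z,r)}\right).\]
This \emph{local Lipschitz constant} is an upper semicontinuous function of $z$.

\begin{theorem}\label{T:Main}
Let $(M,d_M)$ be a proper metric space of finite Nagata dimension, for example a complete doubling space. The following conditions are equivalent.
\begin{enumerate}
\item[{\bf (1)}] $M$ admits a bilipschitz embedding into a Banach space with the RNP.
\item[{\bf (2)}] $M$ is bilipschitz equivalent to a regular subset of some Banach space.
\item[{\bf (3)}] There are $c>0$ and $1$-Lipschitz functions $\psi_n:M\to\R$, $n\in\mathbb N$, such that for all $x,y,z\in M$
\[\sup_n|\psi_n(x)-\psi_n(y)|\ge c\,d_M(x,y)\qquad\hbox{and}\qquad\lim_{n\to\infty}\lip\psi_n(z)=0.\]
\item[{\bf (4)}] $M$ admits a bilipschitz embedding into a reflexive Banach space with an unconditional basis.
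\end{enumerate}
If the Nagata dimension is at most $d$ and {\bf (2)} holds with distortion $D$, then $1/c$ in {\bf (3)} and the distortion in {\bf (4)} can be taken to be at most $C8^dD$, where $C$ is an absolute constant.
\end{theorem}

Condition {\bf (2)} says that the martingale method is complete in this class of spaces. If $M$ does not embed into a reflexive space, then for every bilipschitz map $f$ of $M$ into any Banach space there is a fragment $\gamma$ such that the dyadic difference quotients of $f\circ\gamma$, extended affinely over the gaps, form a divergent martingale. Condition {\bf (3)} refers only to real functions on $M$. Its first requirement alone can be met in every separable metric space, and the functions can be chosen with $\lip\psi_n\equiv0$ in every compact purely $1$-unrectifiable space \cite[Theorem A]{AGPP22}.

The equivalence of {\bf (1)} and {\bf (4)} shows that doubling spaces do not distinguish the RNP from reflexivity. For instance, each doubling subset of $\ell_1$, of the trace class, or of any other separable dual space embeds into a reflexive space. This phenomenon characterizes the RNP.

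\begin{theorem}\label{T:RNP}
A Banach space has the RNP if and only if each of its doubling subsets admits a bilipschitz embedding into a reflexive space. It suffices to consider compact doubling subsets.
\end{theorem}

\begin{remark}
The implication {\bf (1)}$\Rightarrow${\bf (4)} fails for general compact spaces. A bilipschitz map of the cube $\prod_n[0,2^{-n}]\subset\ell_1$ into a reflexive space could be differentiated in all finitely supported directions at almost every point, and the derivative would be a linear embedding of $\ell_1$. We make no claim about {\bf (2)}$\Rightarrow${\bf (1)} for spaces of infinite Nagata dimension.

Also, reflexivity cannot be replaced by superreflexivity. Rapidly shrinking copies of the vertex sets of the Laakso graphs, converging to a point, form a countable compact doubling space. Every countable set is regular, but by \cite{JS09} this space does not embed into a superreflexive space.
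\end{remark}

Let us describe the proof of the main implication, from {\bf (2)} to {\bf (3)} and {\bf (4)}. In Section \ref{S:Flat} we show that a Lipschitz function with small derivatives along the fragments in a Borel set can be approximated by functions with small local Lipschitz constants at \emph{every} point of that set. In Section \ref{S:Tangent} we construct finite-dimensional tangent spaces of $M$ and show that they can be estimated by means of countably many closed sets. In Section \ref{S:Embed} we build the functions $\psi_n$. Near a given point, finitely many of them take care of the almost tangent directions, and the others come from functionals which are smaller and smaller along the curves through that point. Theorem \ref{T:RNP} is proved in Section \ref{S:Doubling}.

\section{Lipschitz functions which are flat on Borel sets}\label{S:Flat}

In this section $M$ is a compact regular subset of a separable Banach space $X$.

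\begin{definition}
A \emph{weight} on $M$ is a family $(W_z)_{z\in M}$ of continuous seminorms on $X$ which contains only finitely many different seminorms, and is such that $W_{z'}\ge W_z$ for all $z'$ in some neighborhood of $z$.
\end{definition}

The sets on which a weight is constant are Borel.

\begin{theorem}\label{T:Flat}
Let $\varphi:M\to\R$ be Lipschitz, let $E\subset M$ be Borel, and let $W$ be a weight with $W_z\le a\|\cdot\|$ for all $z$. Suppose that each fragment $\gamma$ in $E$ satisfies
\begin{equation}\label{E:Hyp}
|(\varphi\circ\gamma)'(t)|\le W_{\gamma(t)}(\gamma'(t))\quad\hbox{for almost all }t.
\end{equation}
Then for each $\ep>0$ there is a function $\psi:M\to\R$ such that
\begin{itemize}
\item[{\bf (a)}] $\|\psi-\varphi\|_\infty\le\ep$;
\item[{\bf (b)}] $|\psi(x)-\psi(y)|\le\max\{|\varphi(x)-\varphi(y)|,a\|x-y\|\}+\ep\|x-y\|$ for all $x,y\in M$;
\item[{\bf (c)}] each $z\in E$ has a neighborhood in $M$ in which
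\[|\psi(x)-\psi(y)|\le W_z(x-y)+\ep\|x-y\|.\]
\end{itemize}
\end{theorem}

For compact $E$ this is a variant of the constructions in \cite{ACP10}, \cite[Section 3]{Bat20} and \cite[Section 2]{AGPP22}. M\'ath\'e has announced that purely unrectifiable Borel sets in Euclidean spaces are uniformly purely unrectifiable (see \cite{Dym19} for this problem). As we recall it, his argument relies on Borel determinacy, and the idea of using determinacy to pass from compact sets to Borel sets should be credited to him. We do not use his result.

Adding a small multiple of the norm to $W$, and the same small number to $a$, we may assume that $W_z\ge b\|\cdot\|$ for some $b>0$ and all $z$. Let $\mathcal C$ be the set of functions $g$ on $M$ satisfying
\[\|g-\varphi\|_\infty\le\ep,\qquad|g(x)-g(y)|\le\max\{|\varphi(x)-\varphi(y)|,a\|x-y\|\}\quad(x,y\in M).\]
It is a nonempty compact subset of $C(M)$. We say that $g$ is \emph{flat on $Q\subset M$} if $|g(x)-g(y)|\le W_z(x-y)$ for all $x,y,z\in Q$.

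\subsection{Compact sets}

\begin{lemma}\label{L:Compact}
For each compact $K\subset E$ there are $g\in\mathcal C$ and $r>0$ such that $g$ is flat on each set of diameter at most $r$ which meets $K$.
\end{lemma}

\begin{proof}
Call $z$ \emph{$r$-admissible} for $(x,y)$ if $x,y,z$ lie in a subset of $M$ which has diameter at most $r$ and meets $K$. Let $c_r(x,y)$ be the least of the number $\max\{|\varphi(x)-\varphi(y)|,a\|x-y\|\}$ and the numbers $W_z(x-y)$ with $r$-admissible $z$. Put
\[g_r(x)=\inf\Big\{\varphi(x_0)+\sum_{i=1}^mc_r(x_{i-1},x_i):\ m\ge0,\ x_i\in M,\ x_m=x\Big\}.\]
Then $\min\varphi\le g_r\le\varphi$ and $|g_r(x)-g_r(y)|\le c_r(x,y)$. So it suffices to find $r$ for which $g_r\ge\varphi-\ep$.

Suppose that there is no such $r$. For each $n$ take a chain with
\[\sum_{i=1}^m c_{1/n}(x_{i-1},x_i)<\varphi(x_m)-\varphi(x_0)-\ep.\]
Since $c_r(x,y)\ge b\|x-y\|$, these chains have bounded lengths. Let $\gamma_n:[0,1]\to X$ be the polygonal line through the chain, with constant speed. Let $u_n$ be the function which is affine on each step and equals $\varphi(x_i)$ at the vertices. Let $w_n$ be constant on each step, with integral over the step equal to $c_{1/n}(x_{i-1},x_i)$. Thus
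\begin{equation}\label{E:Cheap}
\int_0^1w_n<u_n(1)-u_n(0)-\ep.
\end{equation}
On each step one of the following holds:
\begin{itemize}
\item[(i)] $w_n=\max\{|u_n'|,a\|\gamma_n'\|\}$;
\item[(ii)] $w_n=W_z(\gamma_n')$ for some $z\in M$ within $1/n$ of $\gamma_n(t)$, and $(\gamma_n(t),u_n(t))$ is within $O(1/n)$ of the graph $\Gamma$ of $\varphi|_K$.
\end{itemize}
The closed convex hull of $M$ is compact, so we may assume that $\gamma_n\to\gamma$ and $u_n\to u$ uniformly. Let $H=\{t:(\gamma(t),u(t))\in\Gamma\}$. Then $\gamma|_H$ is a fragment in $K$ and $u=\varphi\circ\gamma$ on $H$. By \eqref{E:Hyp}, $u'\le W_{\gamma(t)}(\gamma'(t))$ almost everywhere on $H$. By the Hahn-Banach theorem and the separability of $X$, there is a measurable map $t\mapsto y_t^*\in X^*$ on $H$, with finitely many values, such that
\[|y_t^*|\le W_{\gamma(t)}\qquad\hbox{and}\qquad\int_Hy_t^*(\gamma'(t))\,dt\ge\int_Hu'-\frac\ep2.\]

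Put $v_n(t)=y_t^*(\gamma_n'(t))$ on $H$ and $v_n=u_n'$ off $H$. For almost every $t$ we have $w_n(t)\ge v_n(t)$ for all large $n$. Indeed, if $t\notin H$, then (i) holds for large $n$. If $t\in H$, then both (i) and, for large $n$, (ii) give $w_n(t)\ge W_{\gamma(t)}(\gamma_n'(t))$. The derivatives of a uniformly convergent sequence of real functions with bounded Lipschitz constants converge weak$^*$ in $L_\infty$. Hence Fatou's lemma gives
\[\liminf_n\int_0^1w_n\ge\lim_n\int_0^1v_n=\int_Hy_t^*(\gamma'(t))\,dt+\int_{[0,1]\setminus H}u'\ge u(1)-u(0)-\frac\ep2.\]
This contradicts \eqref{E:Cheap}.
\end{proof}

\subsection{Borel sets, proof of Theorem \ref{T:Flat}}

We use Martin's theorem \cite{Mar75} (see \cite[Theorem 20.5]{Kec95}): in an infinite two-player game of perfect information on a countable tree, one of the players has a winning strategy, provided that the set of plays won by the first player is Borel.

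For each $k\ge1$ choose a finite family $\mathcal U_k$ of closed subsets of $M$ of diameter at most $2^{-k}$, and a Lipschitz partition of unity $(\chi_Q)_{Q\in\mathcal U_k}$ with $\chi_Q=0$ outside $Q$. Put $\Lambda_k=\sum_{Q\in\mathcal U_k}\Lip\chi_Q$, and choose positive $\ep_k\to0$ with $\sum_k\ep_k\Lambda_k\le\ep/2$. Let $\mathcal V_k$ be a finite cover of $\mathcal C$ by closed subsets of diameter at most $\ep_k$.

Players F and P play the following game. In round $k$, F chooses $C_k\in\mathcal V_k$, then P chooses $Q_k\in\mathcal U_k$, and then F decides whether or not to \emph{mark} $Q_k$. The only restriction is that at each moment there must be a function which belongs to all of the chosen sets $C_k$ and is flat on all of the marked sets. Clearly F always has a legal move. By compactness, each play determines a unique $g\in\bigcap_kC_k$, and this $g$ is flat on all marked sets. Player P wins if $\bigcap_kQ_k$ contains a point of $E$ and no set is ever marked. The point of $\bigcap_kQ_k$ depends continuously on the play, on the closed set of plays for which it exists. So the winning condition is Borel.

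\begin{claim}
Player P has no winning strategy.
\end{claim}

\begin{proof}
Suppose that P has one. The plays which follow it, and in which F never marks a set, are the branches of a finitely branching tree. They form a compact space, so the corresponding points of $\bigcap_kQ_k$ form a compact set $K\subset E$. Take $g$ and $r$ from Lemma \ref{L:Compact}. Let F choose sets $C_k$ containing $g$, marking nothing until a round $k$ with $2^{-k}\le r$. The play up to the choice of $Q_k$ can be continued without marks, so $Q_k$ meets $K$. Therefore $g$ is flat on $Q_k$, and F may mark $Q_k$. Then P loses, a contradiction.
\end{proof}

So we may fix a winning strategy of F. For $\beta=(Q_k)\in\prod_k\mathcal U_k$ let $g_\beta\in\mathcal C$ be the function which it produces against the moves $\beta$. Since $C_k$ is chosen before $Q_k$,
\begin{equation}\label{E:Cont}
\|g_\beta-g_{\beta'}\|_\infty\le\ep_k\quad\hbox{if $\beta$ and $\beta'$ agree in the first $k-1$ coordinates.}
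\end{equation}
For $x\in M$ let $\mu_x$ be the product probability measure on $\prod_k\mathcal U_k$ whose $k$-th factor gives mass $\chi_Q(x)$ to $Q$. Define
\[\psi(x)=\int g_\beta(x)\,d\mu_x(\beta).\]
Condition {\bf (a)} is clear. To compare $\psi(x)$ and $\psi(y)$, we change the factors of $\mu_x$ into those of $\mu_y$ one at a time. The numbers $\chi_Q(x)-\chi_Q(y)$, $Q\in\mathcal U_k$, have sum zero. So, by \eqref{E:Cont}, the $k$-th change alters the integral of $g_\beta(y)$ by at most $\ep_k\Lambda_k\|x-y\|$. Also by \eqref{E:Cont}, these integrals converge to $\psi(y)$. Consequently
\begin{equation}\label{E:Average}
|\psi(x)-\psi(y)|\le\int|g_\beta(x)-g_\beta(y)|\,d\mu_x(\beta)+\frac\ep2\|x-y\|,
\end{equation}
and {\bf (b)} follows.

Let $z\in E$ and $L=\max\{\Lip\varphi,a\}$. Denote by $G_m$ the set of those $\beta$ for which $\chi_{Q_k}(z)>0$ for all $k\le m$ and one of $Q_1,\dots,Q_m$ gets marked. For $\mu_z$-almost every $\beta$ we have $\chi_{Q_k}(z)>0$ for all $k$. For such $\beta$ some set gets marked, because F wins. Hence $\mu_z(G_m)>1-\ep/(2L)$ for some $m$.

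The set $G_m$ depends on finitely many coordinates, so $\mu_x(G_m)$ is continuous in $x$. Choose a neighborhood of $z$ on which $\mu_x(G_m)>1-\ep/(2L)$, and which is contained in every $Q\in\mathcal U_1\cup\dots\cup\mathcal U_m$ with $\chi_Q(z)>0$. For $x,y$ in this neighborhood the integrand in \eqref{E:Average} is at most $W_z(x-y)$ on $G_m$ and at most $L\|x-y\|$ elsewhere. This proves {\bf (c)} and completes the proof of Theorem \ref{T:Flat}.\qed

\section{Tangent structure of regular sets}\label{S:Tangent}

In this section and in Section \ref{S:CompactCase}, $X$ is a separable infinite-dimensional Banach space and $M\subset X$ is a compact regular set. We assume that $\diam M\le1$ and that the Nagata dimension of $M$ is at most $d$, where $d\ge1$. We put
\[\theta_k=8^{-k}\quad(0\le k\le d),\qquad s=\theta_d/4,\]
and use the convention $\dist(x,\emptyset)=1$.

\subsection{Tangent spaces and a stratification}

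Fields of subspaces tangent to all curves in a set go back to Alberti, Cs\"ornyei and Preiss \cite{ACP10}. For doubling subsets of Hilbert space, fields with dimension bounded by the Nagata dimension were constructed by David, Eriksson-Bique and Schul \cite{DES25}. We need a version which comes with a stratification.

Fix a countable dense subset $\mathcal D$ of the unit sphere of $X$. For a closed set $A\subset M$, $w\in\mathcal D$ and rational $\delta,\rho>0$, consider the closed set
\[A[w,\delta,\rho]=\{z\in A:\ \dist(z+tw,A)\le\delta|t|\ \hbox{ whenever }|t|\le\rho\}.\]
Let $\mathcal A$ be the smallest family which contains $M$ and is closed under these operations. It is countable. For $z\in M$ put
\[V_z=\{v\in X:\ \dist(z+tv,A)=o(t)\hbox{ as }t\to0\hbox{ for each }A\in\mathcal A\hbox{ containing }z\}.\]
The set $\{(z,v):v\in V_z\}$ is Borel. We shall use the following immediate observation:
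\begin{itemize}
\item[($*$)] If $z\in A\in\mathcal A$, $v\in V_z$, $w\in\mathcal D$ and $\|v-w\|<\delta$, then $z\in A[w,\delta,\rho]$ for all small $\rho$.
\end{itemize}

\begin{lemma}\label{L:Tangent}
Each $V_z$ is a linear subspace, and each fragment $\gamma$ in $M$ satisfies $\gamma'(t)\in V_{\gamma(t)}$ for almost all $t$.
\end{lemma}

\begin{proof}
Clearly $V_z$ is closed under multiplication by scalars. Let $v,v'\in V_z$ with $\|v\|=1$, and let $z\in A\in\mathcal A$. Given $\delta$, choose $w$ and $\rho$ as in ($*$). Then $z+tv'$ is within $o(t)$ of a point $z_t\in A[w,\delta,\rho]$, and $\dist(z_t+tw,A)\le\delta|t|$ for small $t$. Thus $\dist(z+t(v+v'),A)\le2\delta|t|+o(t)$. Since $\delta$ is arbitrary, $v+v'\in V_z$.

Almost every $t$ is a point of differentiability of $\gamma$ and a density point of each of the sets $\gamma^{-1}(A)$, $A\in\mathcal A$, which contain it. For such $t$ we have $\gamma'(t)\in V_{\gamma(t)}$.
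\end{proof}

Below $\sigma,\tau,\pi$ are finite sequences of positive integers. We write $|\sigma|$ for the length of $\sigma$, $\sigma j$ for $\sigma$ followed by $j$, and $\sigma^-$ for $\sigma$ without its last term.

\begin{lemma}\label{L:Strata}
There are closed sets $A_\sigma\subset M$ and finite-dimensional subspaces $Y_\sigma\subset X$, $|\sigma|\le d+1$, such that
\begin{itemize}
\item[{\bf (a)}] $A_\emptyset=M$, $Y_\emptyset=\{0\}$, $A_{\sigma j}\subset A_\sigma$ and $Y_{\sigma j}\supset Y_\sigma$;
\item[{\bf (b)}] $A_\sigma$ is empty if $|\sigma|=d+1$;
\item[{\bf (c)}] if $z\in A_\sigma\setminus\bigcup_jA_{\sigma j}$, then $\dist(v,Y_\sigma)\le s\|v\|$ for all $v\in V_z$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\kappa=s(1+1/s)^{-d}$. Fix a rational $\delta>0$ such that the number $\alpha=(d+1)\delta$ satisfies $(3C_N+2)\alpha<\kappa$. Given $A_\sigma$ and $Y_\sigma$, enumerate all pairs $(w_j,\rho_j)$ in which $w_j\in\mathcal D$, $\dist(w_j,Y_\sigma)>s$, and $\rho_j>0$ is rational. Put
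\[A_{\sigma j}=A_\sigma[w_j,\delta,\rho_j],\qquad Y_{\sigma j}=Y_\sigma+\R w_j.\]
Then {\bf (a)} holds, and {\bf (c)} follows from ($*$).

Suppose that $z\in A_\sigma$ and $|\sigma|=d+1$. Denote by $e_1,\dots,e_{d+1}$ the vectors used in the successive steps leading to $\sigma$, and by $\rho$ the least of the corresponding radii. Each $e_k$ is a unit vector at distance more than $s$ from the span of the previous ones. Removing the terms one by one, starting with the last, we get $\|\sum_k t_ke_k\|\ge\kappa\max_k|t_k|$.

Let $t\in[0,\rho]^{d+1}$. The point $z+t_{d+1}e_{d+1}$ is within $\delta\rho$ of a point of $A_{\sigma^-}$. We add $t_de_d$ to that point and continue in the same way. This gives $h(t)\in M$ with $\|h(t)-z-\sum_k t_ke_k\|\le\alpha\rho$. Take a cover of $M$ from the definition of the Nagata dimension, with $r=3\alpha\rho$. The $h$-preimages of its members have $\ell_\infty$-diameters at most $(3C_N+2)\alpha\rho/\kappa<\rho$. Each point of the cube has a neighborhood whose image has diameter at most $r$, and which therefore meets at most $d+1$ of the preimages.

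So the closures of the preimages form a finite closed cover of the $(d+1)$-dimensional cube, no member meets two opposite faces, and no point belongs to $d+2$ members. This is impossible by Lebesgue's covering theorem \cite[Chapter IV]{HW41}.
\end{proof}

For $z\in M$ we define a sequence $\tau(z)$ as follows. We start with the empty sequence and, as long as possible, append to the current sequence $\sigma$ the least $j$ for which $z\in A_{\sigma j}$. Then $|\tau(z)|\le d$, and {\bf (c)} applies to $z$ with $\sigma=\tau(z)$. In particular, the unit sphere of $V_z$ lies within $s<1/4$ of a compact set, so $V_z$ is finite-dimensional. A point of $V_z$ nearest to $u$ has norm at most $2\|u\|$. Hence
\begin{equation}\label{E:Cone}
\dist(u,V_z)\ge\dist(u,Y_{\tau(z)})-2s\|u\|\qquad(u\in X).
\end{equation}

Let $L_\sigma$ be the union of the sets $A_{\pi i}$ over all $\pi$ and $i$ such that $\pi j$ is an initial segment of $\sigma$ for some $j>i$. This union is finite, so $L_\sigma$ is closed. Put $S_\sigma=A_\sigma\setminus L_\sigma$. By the definitions,
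\begin{equation}\label{E:Strata}
z\in S_\sigma\quad\hbox{if and only if}\quad\sigma\hbox{ is an initial segment of }\tau(z).
\end{equation}

\subsection{Estimates of the tangent spaces by closed sets}

The spaces $V_z$ depend on $z$ only in a Borel way. The next lemma replaces them by information which can be read off from small neighborhoods of $z$.

\begin{lemma}\label{L:Closed}
There are closed sets $Z_j\subset M$, vectors $v_j\in X$ and numbers $\delta_j>0$, $j\in\mathbb N$, such that
\begin{itemize}
\item[{\bf (a)}] $\dist(v_j,V_z)\le\delta_j$ for all $z\in Z_j$;
\item[{\bf (b)}] for each $1$-Lipschitz fragment $\gamma$ in $M$ and almost all $t$,
\[\inf\{\|\gamma'(t)-v_j\|+\delta_j:\ \gamma(t)\in Z_j\}=0.\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $v\in X$ and $\delta>0$. Let $\{x_i^*\}$ be a countable weak$^*$ dense subset of $\{x^*\in B_{X^*}:x^*(v)>\delta\}$ (which may be empty), and put
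\[G_i=\{z\in M:\ |x_i^*(u)|\le\tfrac\delta8\|u\|\hbox{ for all }u\in V_z\}.\]
By the Hahn-Banach theorem and the finite-dimensionality of $V_z$, these sets cover $\{z:\dist(v,V_z)>\delta\}$. The complement of $G_i$ is the projection of a Borel subset of $M\times X$ with $\sigma$-compact sections. Such projections are Borel by the Arsenin-Kunugui theorem \cite[Theorem 18.18]{Kec95}.

By Lemma \ref{L:Tangent}, Theorem \ref{T:Flat} applies to $\varphi=x_i^*$, $E=G_i$, the constant weight $\frac\delta8\|\cdot\|$ and $a=\frac\delta8$. Let $\psi_i$ be the function obtained for some $\ep_i<\delta/8$. The set $U_i=\{z:\lip\psi_i(z)<\delta/4\}$ is open and contains $G_i$.

Call a $1$-Lipschitz fragment $\gamma:K\to M$ \emph{straight} if $\diam K\le1$ and
\begin{equation}\label{E:Straight}
\|\gamma(t)-\gamma(t')-(t-t')v\|\le\tfrac\delta2|t-t'|
\end{equation}
for all $t,t'\in K$. For such $\gamma$ and $t>t'$ we have
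\[x_i^*(\gamma(t)-\gamma(t'))\ge\tfrac\delta2(t-t')\ge\tfrac\delta8\|\gamma(t)-\gamma(t')\|.\]
By Theorem \ref{T:Flat}{\bf (b)}, the function $x_i^*(\gamma(t))-\psi_i(\gamma(t))+\ep_it$ is nondecreasing on $K$. Its total increase is at most $3\ep_i$, and its derivative is at least $\delta/4$ almost everywhere on $\gamma^{-1}(U_i)$. So $\gamma^{-1}(U_i)$ has measure at most $12\ep_i/\delta$.

Given $m\in\mathbb N$, choose the $\ep_i$ so that $\sum_i12\ep_i/\delta<1/m$, and put $Z(v,\delta,m)=M\setminus\bigcup_iU_i$. This set is closed, and $\dist(v,V_z)\le\delta$ on it. Each straight fragment takes values in $\bigcup_mZ(v,\delta,m)$ almost everywhere.

Now let $\gamma:K\to M$ be any $1$-Lipschitz fragment. Each $t$ with $\|\gamma'(t)-v\|<\delta/2$ belongs to one of the compact sets
\[K_n=\{t\in K:\ \eqref{E:Straight}\hbox{ holds for all }t'\in K\hbox{ with }|t-t'|<1/n\}.\]
The restriction of $\gamma$ to a compact subset of $K_n$ of diameter less than $1/n$ is straight. Hence $\gamma(t)\in\bigcup_mZ(v,\delta,m)$ for almost all such $t$. It remains to enumerate the triples $(Z(v,\delta,m),v,\delta)$ with $v$ in a countable dense subset of $X$, rational $\delta$, and $m\in\mathbb N$.
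\end{proof}

For $Q\subset M$ and $k\ge0$ define a seminorm on $X$ by
\[N_{Q,k}(u)=\inf\Big\{\Big\|u-\sum_ja_jv_j\Big\|+\sum_j|a_j|\delta_j:\ a_j\in\R\Big\},\]
where the sums are over those $j\le k$ for which $Z_j$ meets $Q$. These seminorms decrease with $k$, and $N_{Q,0}=\|\cdot\|$. We write $N_{z,k}=N_{\{z\},k}$ and $N_z=\lim_kN_{z,k}$. Since the sets $Z_j$ are closed, we have:
\begin{itemize}
\item[{\bf (N1)}] If $z\in Q$, then $N_{Q,k}\le N_{z,k}$, with equality if $\diam Q$ is small enough in terms of $z$ and $k$. In particular, $(N_{z,k})_{z\in M}$ is a weight.
\end{itemize}
Lemma \ref{L:Closed}, after a rescaling of the parameter of $\gamma$, gives:
\begin{itemize}
\item[{\bf (N2)}] $N_z(u)\ge\dist(u,V_z)$ for all $z$ and $u$.
\item[{\bf (N3)}] $N_{\gamma(t)}(\gamma'(t))=0$ almost everywhere, for each fragment $\gamma$ in $M$.
\end{itemize}

To measure the convergence of $N_{z,k}$ to $N_z$ we put
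\[E_{j,k}=\{z\in M:\ N_{z,k}(u)\le3N_z(u)+8^{-j}\|u\|\hbox{ for all }u\in X\}.\]
These sets are Borel, since it suffices to test countably many $u$. They decrease with $j$, and $E_{0,k}=M$. Let
\[\omega_k(z)=\min\{2^{-j}:\ 0\le j\le k,\ z\in E_{j,k}\}.\]

\begin{lemma}\label{L:Omega}
$\lim_{k\to\infty}\omega_k(z)=0$ for every $z\in M$.
\end{lemma}

\begin{proof}
Fix $z$ and $j$. By Dini's theorem, for large $k$ we have $N_{z,k}\le N_z+\frac128^{-j}\|\cdot\|$ on $V_z$. Given $u\in X$, let $v$ be a nearest point of $V_z$. Then $\|v\|\le2\|u\|$, and $\|u-v\|\le N_z(u)$ by {\bf (N2)}. Therefore
\[N_{z,k}(u)\le\|u-v\|+N_z(v)+8^{-j}\|u\|\le3N_z(u)+8^{-j}\|u\|.\qedhere\]
\end{proof}

\subsection{Flattening of linear functionals}

\begin{proposition}\label{P:Functional}
Let $Q\subset M$ be Borel, let $k\ge0$, and let $x^*\in X^*$ satisfy $|x^*|\le N_{Q,k}$. Let $F\subset M$ be closed (possibly empty), and let $0<\ep\le1$. Then there is a function $g:M\to\R$ with $\Lip g\le1+\ep$ such that
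\[|g(x)-x^*(x)|\le\ep\dist(x,F)^3\quad(x\in M),\qquad\lip g(z)\le\omega_k(z)+\ep\quad(z\in Q\setminus F).\]
\end{proposition}

\begin{proof}
{\bf The case $F=\emptyset$.} For $0\le j\le k$ define weights
\[W^j_z(u)=4^j\inf\{N_{z,k}(u_1)+8^{-j}\|u_2\|:\ u=u_1+u_2\}.\]
We have $W^0_z=N_{z,k}$ and $W^j_z\le2^{-j}\|\cdot\|$. Suppose that $j\ge1$, $z\in E_{j,k}$ and $N_z(u)=0$. If $u=u_1+u_2$, then $N_z(u_2)=N_z(u_1)\le N_{z,k}(u_1)$, and so
\[N_{z,k}(u)\le N_{z,k}(u_1)+3N_z(u_2)+8^{-j}\|u_2\|\le4\left(N_{z,k}(u_1)+8^{-j}\|u_2\|\right).\]
Thus for such $z$ and $u$
\begin{equation}\label{E:Levels}
W^{j-1}_z(u)\le4^{j-1}N_{z,k}(u)\le W^j_z(u).
\end{equation}

Put $\xi=\ep/(k+1)$. We construct functions $g_0,\dots,g_k$ such that
\begin{itemize}
\item[(i)] $\|g_j-x^*\|_\infty\le j\xi$ and $\Lip g_j\le1+j\xi$;
\item[(ii)] each $z\in Q\cap E_{j,k}$ has a neighborhood in which
\[|g_j(x)-g_j(y)|\le W^j_z(x-y)+j\xi\|x-y\|;\]
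\item[(iii)] $\lip g_j(z)\le2^{-i}+j\xi$ whenever $i\le j$ and $z\in Q\cap E_{i,k}$.
\end{itemize}
By {\bf (N1)} we may take $g_0=x^*|_M$. Suppose that $g_{j-1}$ has been constructed. By (ii), {\bf (N3)} and \eqref{E:Levels}, it satisfies the hypothesis of Theorem \ref{T:Flat} for the set $Q\cap E_{j,k}$, the weight $W^j+(j-1)\xi\|\cdot\|$, and $a=2^{-j}+(j-1)\xi$. Let $g_j$ be the function given by that theorem with error $\xi$. Conclusions {\bf (a)} and {\bf (b)} give (i). Conclusion {\bf (c)} gives (ii), and hence (iii) for $i=j$. For $i<j$, condition (iii) follows from the inequality $\lip g_j\le\max\{\lip g_{j-1},a\}+\xi$, which is a consequence of {\bf (b)}. The function $g=g_k$ is as required.
\medskip

{\bf The general case.} Let $(\chi_i)$ be a locally finite Lipschitz partition of unity on $M\setminus F$ with compact supports in $M\setminus F$, extended by zero to $F$. Choose $0<\ep_i\le\ep/2$ so that $\sum_i\ep_i\Lip\chi_i\le\ep/2$ and $\ep_i\le\ep\dist(\cdot,F)^3$ on the support of $\chi_i$. Let $g^i$ be given by the first case with error $\ep_i$, and put $g=x^*+\sum_i\chi_i\,(g^i-x^*)$. The required bound on $|g-x^*|$ is clear. Further,
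\[\begin{split}g(x)-g(y)={}&\sum_i\chi_i(x)\,(g^i(x)-g^i(y))+\Big(1-\sum_i\chi_i(x)\Big)x^*(x-y)\\&+\sum_i(\chi_i(x)-\chi_i(y))\,(g^i(y)-x^*(y)).\end{split}\]
The first line is a convex combination, and the second is at most $\frac\ep2\|x-y\|$ in absolute value. This gives the bound on $\Lip g$. Near a point outside $F$ only finitely many $\chi_i$ are nonzero and their sum is $1$, which gives the bound on $\lip g$.
\end{proof}

\section{Construction of the embedding, proof of Theorem \ref{T:Main}}\label{S:Embed}

\subsection{The compact case}\label{S:CompactCase}

We keep the assumptions and the notation of Section \ref{S:Tangent}.

\begin{proposition}\label{P:Sequence}
There are $3$-Lipschitz functions $\psi_n:M\to[-1,1]$ such that $\|\psi_n\|_\infty\to0$, $\lip\psi_n(z)\to0$ for every $z\in M$, and
\begin{equation}\label{E:Lower}
\sup_n|\psi_n(x)-\psi_n(y)|\ge\frac{\theta_d}{40}\|x-y\|\qquad(x,y\in M).
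\end{equation}
\end{proposition}

All of the functions will be obtained by the same procedure. A \emph{probe} of \emph{size} $h\in(0,1]$ consists of the following data:
\begin{itemize}
\item a relatively open set $Q\subset M$ with $\diam Q\le6h$, and a closed set $F\subset Q$;
\item a vector $w\in X$ and a number $c$ with $0<c\le\|w\|$;
\item a Lipschitz function $\eta:M\to[0,1]$ whose closed support is contained in $Q$;
\item numbers $\lambda,\ep\in(0,h]$ with $\lambda\Lip\eta\le h$.
\end{itemize}
The \emph{depth} of the probe is the largest integer $k\in[0,1/h]$ for which $N_{Q,k}(w)\ge c$. By the Hahn-Banach theorem there is a functional $x^*$ with $|x^*|\le N_{Q,k}$ and $x^*(w)\ge c$. Let $g$ be the function given by Proposition \ref{P:Functional} for $Q,k,x^*,F,\ep$. The two \emph{functions of the probe} are
\[\lambda\eta\cos(g/\lambda)\qquad\hbox{and}\qquad\lambda\eta\sin(g/\lambda).\]
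They have the following properties.
\begin{itemize}
\item[{\bf (P1)}] They are $3$-Lipschitz and bounded by $h$. Their local Lipschitz constants vanish outside $Q$ and do not exceed $\omega_k(z)+2h$ at $z\in Q\setminus F$.
\item[{\bf (P2)}] If $\eta(x)=\eta(y)=1$ and $\|x-y\|\le\lambda$, then one of them satisfies $|\psi(x)-\psi(y)|\ge\frac25|g(x)-g(y)|$.
\end{itemize}
To verify {\bf (P2)}, note that $|g(x)-g(y)|\le\pi\lambda$. So the corresponding chord of the circle of radius $\lambda$ has length at least $\frac2\pi|g(x)-g(y)|$, and $\frac{\sqrt2}\pi>\frac25$.

\begin{proof}[Proof of Proposition \ref{P:Sequence}]
For a pair $x\ne y$ in $M$ we write $r=\|x-y\|$ and $u=(x-y)/r$.
\medskip

\noindent{\bf Step 1. Probes attached to the strata.} Assign distinct positive integers $\nu(\sigma)$ to the sequences $\sigma$. Fix $\sigma$ with $l=|\sigma|\in\{1,\dots,d\}$. Consider the unit vectors $u$ satisfying
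\begin{equation}\label{E:Directions}
\dist(u,Y_\sigma)<\theta_l,\qquad\dist(u,Y_{\sigma^-})\ge\theta_{l-1}.
\end{equation}
Since $Y_\sigma$ is finite-dimensional, there is a finite set $\Gamma_\sigma\subset Y_\sigma$ such that each of these vectors is within $2\theta_l$ of $\Gamma_\sigma$. Discarding the unnecessary elements, we may assume that
\begin{equation}\label{E:Net}
\|w\|\le2\quad\hbox{and}\quad\dist(w,Y_{\sigma^-})\ge6\theta_l\qquad(w\in\Gamma_\sigma).
\end{equation}
The set $S_\sigma$ is the union of the compact sets
\[\{z\in A_\sigma:\ 2^{-m}\le\dist(z,L_\sigma)\le2^{1-m}\},\qquad m\ge1.\]
Write the $m$-th of them as a finite union of nonempty compact \emph{pieces} of diameter at most $h=2^{-m-\nu(\sigma)}$. For each piece $F$ and each $w\in\Gamma_\sigma$ form a probe of size $h$ as follows: $Q$ is the open $h$-neighborhood of $F$ in $M$, $c=5\theta_l$, $\ep=h$, the function $\eta$ equals $1$ on a neighborhood of $F$, and $\lambda$ is sufficiently small.

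The set $Q$ is disjoint from $L_\sigma$. For fixed $\sigma$, each point of $M$ lies in $Q$ for only finitely many of these probes. Also, among the probes for all $\sigma$ together, only finitely many have size exceeding a given positive number.

\begin{claim}\label{C:First}
Let $z\in M$. All but finitely many probes of Step 1 with $z\in Q$ satisfy $z\notin F$ and $N_z(w)\ge c$.
\end{claim}

Let $\tau=\tau(z)$, and consider a probe attached to $\sigma$ with $z\in Q$. There are only finitely many such probes for which $\sigma$ is an initial segment of $\tau$. For all others, $z\notin F$ by \eqref{E:Strata}.

Suppose that neither of $\sigma$, $\tau$ is an initial segment of the other. Then $\sigma$ begins with $\pi i$ and $\tau$ begins with $\pi j$ for some $\pi$ and $i\ne j$. If $j<i$, then $z\in A_{\pi j}\subset L_\sigma$, contrary to $z\in Q$. If $i<j$, then $F\subset A_{\pi i}\subset L_\tau$, so $\diam Q\ge\dist(z,L_\tau)>0$. This happens for only finitely many probes.

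In the remaining case $\tau$ is a proper initial segment of $\sigma$, so $Y_\tau\subset Y_{\sigma^-}$. By {\bf (N2)}, \eqref{E:Cone} and \eqref{E:Net}, we get $N_z(w)\ge6\theta_l-4s\ge5\theta_l$. The claim is proved.
\medskip

Call a pair $(x,y)$ \emph{resolved} if $|\psi(x)-\psi(y)|\ge\theta_dr$ for some function $\psi$ of a probe of Step 1.

\begin{claim}\label{C:Resolved}
For each $z\in M$ there is $r_z>0$ such that every pair with $r<r_z$, $\|x-z\|\le3\sqrt r$ and $\dist(u,Y_{\tau(z)})<\theta_d$ is resolved.
\end{claim}

For each nonempty initial segment $\sigma$ of $\tau(z)$ fix a piece of $S_\sigma$ which contains $z$. These pieces carry finitely many probes, and $r_z$ will depend only on them.

Given a pair as in the claim, let $\sigma$ be the shortest initial segment of $\tau(z)$ with $\dist(u,Y_\sigma)<\theta_{|\sigma|}$. It is nonempty because $\theta_0=1$, and \eqref{E:Directions} holds with $l=|\sigma|$. Take $w\in\Gamma_\sigma$ with $\|u-w\|\le2\theta_l$, and consider the probe formed from $w$ and the fixed piece $F$ of $S_\sigma$. Its functional has norm at most $1$, so $x^*(u)\ge5\theta_l-2\theta_l\ge3\theta_d$. Both $x$ and $y$ are within $4\sqrt r$ of $z\in F$. Hence
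\[g(x)-g(y)\ge3\theta_dr-2(4\sqrt r)^3.\]
If $r$ is small enough, then the right-hand side is at least $\frac52\theta_dr$, $\eta(x)=\eta(y)=1$, and $r\le\lambda$. The claim now follows from {\bf (P2)}.
\medskip

\noindent{\bf Step 2. Probes attached to unresolved pairs.} For each $m\ge1$ consider the unresolved pairs with $2^{-m}<r\le2^{1-m}$. By compactness we can select finitely many of them so that for each such pair $(x',y')$ there is a selected one, $(x,y)$, with
\[\max\{\|x-x'\|,\|y-y'\|\}\le\theta_d2^{-m}/120.\]
For each selected pair form a probe of size $h=\sqrt r$ with
\[Q=\{z\in M:\|z-x\|<3\sqrt r\},\quad F=\emptyset,\quad w=u,\quad c=\frac{\theta_d}2,\quad\lambda=r,\quad\ep=\frac{\theta_dr}8.\]
As $\eta$ we take a $1/\sqrt r$-Lipschitz function which equals $1$ within distance $\sqrt r$ of $x$ and vanishes beyond distance $2\sqrt r$. Again only finitely many probes have size exceeding a given positive number.

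For such a probe $g(x)-g(y)\ge cr-2\ep=\theta_dr/4$. By {\bf (P2)}, one of its functions satisfies $|\psi(x)-\psi(y)|\ge\theta_dr/10$. Since $\psi$ is $3$-Lipschitz, for $(x',y')$ as above we get
\[|\psi(x')-\psi(y')|\ge\frac{\theta_dr}{10}-\frac{6\theta_dr}{120}=\frac{\theta_dr}{20}\ge\frac{\theta_d}{40}\|x'-y'\|.\]

Suppose that $z\in Q$ and $r<r_z$. The pair $(x,y)$ is unresolved, so Claim \ref{C:Resolved} gives $\dist(u,Y_{\tau(z)})\ge\theta_d$. By {\bf (N2)} and \eqref{E:Cone}, $N_z(w)\ge\theta_d-2s=c$. So Claim \ref{C:First} holds for the probes of Step 2 as well.
\medskip

\noindent{\bf Step 3. Conclusion.} Let $(\psi_n)$ list the functions of all probes, with zero functions added if there are finitely many. We have proved \eqref{E:Lower}, and $\|\psi_n\|_\infty\to0$ by {\bf (P1)}.

Fix $z\in M$ and $k_0\in\mathbb N$. All but finitely many probes with $z\in Q$ satisfy $z\notin F$, $N_z(w)\ge c$, $1/h\ge k_0$ and, by {\bf (N1)}, $N_{Q,k_0}=N_{z,k_0}$. For these probes $N_{Q,k_0}(w)\ge N_z(w)\ge c$, so their depth is at least $k_0$. Thus along the probes with $z\in Q$, if there are infinitely many, the sizes tend to $0$ and the depths tend to $\infty$. By {\bf (P1)} and Lemma \ref{L:Omega}, $\lip\psi_n(z)\to0$.
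\end{proof}

\subsection{Proof of Theorem \ref{T:Main}}

Reflexive spaces have the RNP, so {\bf (4)} implies {\bf (1)}. A Lipschitz map from an interval into a space with the RNP is differentiable almost everywhere \cite[Chapter 5]{BL00}. Extending fragments affinely over the gaps, we see that {\bf (1)} implies {\bf (2)}.
\medskip

\noindent{\bf (3) implies (2).} Fix $x_0\in M$. The map $f(x)=(\psi_n(x)-\psi_n(x_0))_n$ is a bilipschitz embedding into $\ell_\infty$. Let $\gamma:K\to M$ be a fragment, and let $p$ be the extension of $f\circ\gamma$ which is affine on the gaps of $K$. The coordinatewise derivative $v(t)$ of $p$ exists almost everywhere and is bounded. It is constant on each gap. Almost everywhere on $K$ it belongs to $c_0$, because $|v_n(t)|\le\Lip\gamma\cdot\lip\psi_n(\gamma(t))$. So $v$ is essentially separably valued and has measurable coordinates, which makes it strongly measurable. Hence $p$ is an indefinite Bochner integral of $v$, and is differentiable almost everywhere.
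\medskip

\noindent{\bf (2) implies (3) and (4).} We may assume that $M$ is a regular subset of a separable infinite-dimensional space $X$, that $0\in M$, and that $d\ge1$. For $k\ge0$ let $M_k=\{x\in M:\|x\|\le2^{k+2}\}$. Proposition \ref{P:Sequence}, after rescaling, gives $3$-Lipschitz functions $\psi_{k,n}$ on $M_k$ with $|\psi_{k,n}|\le2^{k+3}$.

For $k\ge1$ let $\chi_k:M\to[0,1]$ be a $2^{3-k}$-Lipschitz function which equals $1$ if $2^{k-2}\le\|x\|\le2^{k+1}$, and vanishes unless $2^{k-3}<\|x\|<3\cdot2^k$. Let $\chi_0$ be defined in the same way, but without the lower bounds on $\|x\|$. Arrange the function $\|x\|$ and all products $\chi_k\psi_{k,n}$, extended by zero, in one sequence $(\varphi_n)$.

These functions are $67$-Lipschitz, and all but one have bounded supports. Near each point only finitely many $\chi_k$ are nonzero. Therefore
\begin{equation}\label{E:Null}
\varphi_n(z)\to0\quad\hbox{and}\quad\lip\varphi_n(z)\to0\qquad(z\in M).
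\end{equation}
Let $\|y\|\le\|x\|$, and let $k\ge0$ be least with $\|x\|\le2^k$. If $\|y\|\ge\|x\|/2$, then $\chi_k(x)=\chi_k(y)=1$ and \eqref{E:Lower} applies. Otherwise $\|x\|-\|y\|\ge\|x-y\|/3$. So in all cases
\begin{equation}\label{E:Lower2}
\sup_n|\varphi_n(x)-\varphi_n(y)|\ge\frac{\theta_d}{40}\|x-y\|.
\end{equation}
This proves {\bf (3)}.

Put $f(x)=\frac1{67}(\varphi_n(x)-\varphi_n(0))_n\in c_0$ and
\[T=\left\{\frac{f(x)-f(y)}{\|x-y\|}:\ x,y\in M,\ x\ne y\right\}\subset B_{c_0}.\]
We show that each coordinatewise limit of a sequence in $T$ belongs to $c_0$. Since $M$ is proper, we may assume that each of the two corresponding sequences of points either converges or tends to infinity. If they converge to distinct points, we use the first part of \eqref{E:Null}. If they converge to the same point $z$, the $n$-th coordinate of the limit is bounded by $\lip\varphi_n(z)$, and we use the second part. If one of them tends to infinity, the limit has at most one nonzero coordinate.

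The same property then holds for the set $T'$ of coordinatewise products $mt$ with $t\in T$ and $m\in B_{\ell_\infty}$. On bounded subsets of $c_0$ coordinatewise convergence is weak convergence, so $T'$ is relatively weakly compact. By Krein's theorem its closed convex hull $W$ is weakly compact.

We apply the construction of Davis, Figiel, Johnson and Pe\l czy\'nski \cite[Lemma 1]{DFJP74}. Let $\|\cdot\|_j$ be the gauge of $2^jW+2^{-j}B_{c_0}$, and let $R$ be the space of those $a\in c_0$ for which $\|a\|_R=(\sum_{j\ge1}\|a\|_j^2)^{1/2}$ is finite. Their lemma states that $R$ is a Banach space, which is reflexive when $W$ is weakly compact. Clearly $W\subset B_R$ and $\|a\|_\infty\le3\|a\|_R$. Together with \eqref{E:Lower2}, this shows that $f:M\to R$ has distortion at most $C8^d$.

Finally, multiplication by each $m\in B_{\ell_\infty}$ preserves $W$, so it is a contraction of $R$. By reflexivity, the truncations of each $a\in R$ converge weakly to $a$. Hence the unit vectors which belong to $R$ span a dense subspace and form an unconditional basis of $R$. This proves {\bf (4)}. The statement about constants follows from the estimates above.\qed

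\section{Doubling subsets of non-RNP spaces, proof of Theorem \ref{T:RNP}}\label{S:Doubling}

If $X$ has the RNP, we apply Theorem \ref{T:Main} to the closure of the given doubling subset. The converse follows from the next proposition. Its proof is a variant of the constructions of thick families of geodesics in \cite{Ost14a,Gar19}, arranged so that the result is doubling. The martingale argument is that of \cite{Ost13}.

\begin{proposition}
Each Banach space without the RNP contains a compact doubling set which admits no bilipschitz embedding into a Banach space with the RNP.
\end{proposition}

\begin{proof}
After renorming, the space is $\R\oplus_\infty Y$, where $Y$ does not have the RNP. Then $Y$ contains a bounded bush \cite[Chapter 5]{BL00}. That is, there are $\delta>0$ and a nonempty set $B\subset B_Y$ such that each $y\in B$ is a finite convex combination $\sum_i\lambda_iy_i$ with $\lambda_i>0$, $y_i\in B$ and $\|y_i-y\|\ge\delta$.
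\medskip

\noindent{\bf Construction.} By a \emph{segment} we mean a set $I=\{p+t(1,y):0\le t\le\ell\}$ with $y\in B$ and $\ell>0$. Given $N\in\mathbb N$, we refine $I$ as follows. We keep its first and last quarters and divide its middle half into $N$ equal parts. Each part is replaced by a chain of parallelograms, the $i$-th of which has sides $a_i(1,y)$ and $a_i(1,y_i)$, where $a_i=\lambda_i\ell/(4N)$. The chain has the same ends as the part, since $\sum_ia_i(2,y+y_i)=\frac\ell{2N}(1,y)$.

The \emph{children} of $I$ are the two quarters and all sides of the parallelograms. Their union is the union of two graphs of $1$-Lipschitz $Y$-valued functions. All of the parallelograms are within $\ell/(2N)$ of the middle half of $I$.

Let $\mathcal G_0$ consist of one segment over $[0,1]$. We construct finite families $\mathcal G_n$ in which distinct segments meet only at common endpoints and each point belongs to at most four segments. Given $\mathcal G_n$, we use compactness to choose $e_{n+1}>0$ such that each ball of radius $100e_{n+1}$ meets at most four of its segments. For $n\ge1$ we also require $e_{n+1}\le e_n/2$. Let $\mathcal G_{n+1}$ consist of the children of all segments of $\mathcal G_n$. The middle half of a segment is at a positive distance from the other segments. So for large $N$ the family $\mathcal G_{n+1}$ has the required properties, and each child is within $e_{n+1}$ of its parent.

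Let $M$ be the closure of the set of all endpoints of all segments. Each point of $M$ is within $2e_{n+1}$ of $\bigcup\mathcal G_n$. In particular, $M$ is compact.
\medskip

\noindent{\bf The doubling property.} Let $p\in M$ and $10e_{n+2}\le r<10e_{n+1}$, where $n\ge0$. Each point of $M\cap B(p,r)$ is within $r/5$ of a point of $\bigcup\mathcal G_{n+1}$ in $B(p,2r)$. The segments of $\mathcal G_{n+1}$ which meet $B(p,2r)$ have at most four parents, so they lie on eight $1$-Lipschitz graphs. The part of such a graph in $B(p,2r)$ is covered by $80$ sets of diameter at most $r/20$. Hence $M\cap B(p,r)$ is covered by $640$ sets of diameter less than $r/2$. For $r\ge10e_1$ we argue in the same way with the segment of $\mathcal G_0$.
\medskip

\noindent{\bf Non-embeddability.} Let $f$ map $M$ into a Banach space $Z$ so that
\[c\|p-q\|\le\|f(p)-f(q)\|\le\|p-q\|\]
for some $c>0$. We choose polygonal paths $\Pi_n$ over $[0,1]$, made of segments of $\mathcal G_n$. The path $\Pi_0$ is the initial segment, and $\Pi_{n+1}$ is made of children of the segments of $\Pi_n$.

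To specify $\Pi_{n+1}$ we have to choose one of the two ways through each parallelogram. Consider one with side length $a$, ends $p,p'$, and middle vertices $q,q'$. Since $\|f(q)-f(q')\|\ge c\delta a$, one of the middle vertices, say $q$, satisfies $\|2f(q)-f(p)-f(p')\|\ge c\delta a$. We let $\Pi_{n+1}$ pass through it.

Let $h_n:[0,1]\to Z$ be the piecewise affine function which interpolates $f$ at the vertices of $\Pi_n$. The derivatives $h_n'$ form a martingale bounded by $1$. Over the parallelogram considered above, $h_n'$ is constant, while $h_{n+1}'$ takes two values at distance at least $c\delta$, each on an interval of length $a$. The parallelograms lie over a set of measure $1/2$. Therefore $\|h_{n+1}'-h_n'\|_{L_1(Z)}\ge c\delta/4$ for all $n$. By Chatterji's theorem \cite{Cha68}, bounded martingales in a space with the RNP converge in $L_1$. So $Z$ does not have the RNP.
\end{proof}

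\end{document}
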